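\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\sh}[1]{\par\bigskip\noindent{\bf #1}\par\nobreak\medskip}
\newcommand{\co}{\colon\thinspace}
\newcommand{\inv}{^{-1}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\s}{\sigma}
\newcommand{\shift}{\operatorname{sh}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{Dthm}{Dehornoy's theorem}
\newtheorem*{Sthm}{Subword property}

\begin{document}

\centerline{\Large\bf Rigidity and flexibility of braid orderings}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}\medskip

\noindent
We prove that, for $n\ge5$, every ordering of the braid group $B_n$, and
every action of $B_n$ on the line without a global fixed point, has one of
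three types. It is governed by the exponent sum, or by curve diagrams on $n$
strings, or it has {\sl cone type}, in which case curve diagrams govern the
subgroup $B_{n-1}$. We deduce that exactly twelve orderings of the braid
groups are compatible with adding strings on either side, and that all are
evident variants of Dehornoy's ordering.

An action of cone type has an order $m\ge2$, and hyperbolic orbifolds give an
example for each $m$. For every large $m$ we construct a continuum of such
actions, no two of them semiconjugate.

\medskip\noindent
{\bf AMS Classification numbers}\quad Primary: 20F60, 20F36\quad
Secondary: 37E10, 57K20

\setcounter{section}{-1}
\section{Introduction}

Dehornoy \cite{D} discovered that the braid group $B_n$ has an invariant total
order. A braid is positive if it can be written so that the lowest generator
present has only positive exponents. Fenn, Greene, Rolfsen, Rourke and Wiest
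\cite{FGRRW} ordered braids by comparing curve diagrams in the punctured disk,
and found the same ordering. Several other constructions lead back to it
\cite{DDRW}. Short and Wiest \cite{SW}, following Thurston, obtained many
relatives by using a geodesic ray in place of the curve diagram. We take up
the converse question: must an ordering of $B_n$ come from curve diagrams?

An ordering gives an action on $\R$ with a base point, so we work with
actions. The first curves of all curve diagrams form an ordered set, whose
completion is a line $L_n$ on which $B_n$ acts. Write $e$ for the exponent sum
and $\Delta_n^2$ for the full twist. Our main result (theorem \ref{main}) is
that, for $n\ge5$, an action of $B_n$ on $\R$ without a global fixed point
has one of three types.
\begin{itemize}
\item[(a)] It is semiconjugate to the action by translations given by $e$.
\item[(b)] It is semiconjugate to the action on $L_n$ in which $\beta$ acts
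as $\Delta_n^{2je(\beta)}\beta$, for some $j\in\Z$.
\item[(c)] Its restriction to $B_{n-1}$ is as in (b), and $\Delta_n^2$ acts on
$L_{n-1}$ as the power $m+jn(n-1)$ of $\Delta_{n-1}^2$, for some integer
$m\ge2$.
\end{itemize}
We call (c) a {\sl cone action of order $m$}. For an ordering, this result
describes the leading comparison between two braids. Ties are broken in a
convex subgroup, on which any ordering may be used. There is a parallel result
for the commutator subgroup $B_n'$, which was shown in \cite{FGRRW} to be
orderable but not locally indicable. The bound $n\ge5$ is sharp.

The theorem helps to explain why one ordering keeps reappearing. An ordering
of all the braid groups which is unaffected by adding a straight string on
either side is Dehornoy's, up to reflection, reversal and comparing exponent
sums first (theorem \ref{natural}). It also follows that a homomorphism from
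$B_n$ to any orderable group has cyclic image or is injective on $B_{n-1}$.
In the other direction, cone actions exist for all $m\ge2$, and for large $m$
they form a continuum of semiconjugacy classes (theorems \ref{orb} and
\ref{wild}).

The closest earlier work is that of Mann and Wolff \cite{MW} and of Ba, Clay
and Ghaswala \cite{BCG}. The former proved that the mapping class group of a
closed surface of genus at least two, with one marked point, has only one
nontrivial action on the circle up to semiconjugacy. The latter characterised
those actions of $B_n$ whose translation numbers agree with the
Nielsen--Thurston ones. Here we treat all actions, with no hypothesis on
translation numbers, and we find that the analogue of the Mann--Wolff theorem
for braids is false.

Section 1 describes the line $L_n$. In section 2 we prove the main theorem,
and in section 3 we deduce the uniqueness of Dehornoy's ordering. Cone actions
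are constructed in section 4 and deformed in section 5. Section 6 shows that
some of the results cannot be improved.

\section{Curves and the standard line}

Our orderings are left invariant; inversion converts them to the right
invariant orderings of \cite{FGRRW}. Actions are on the left and preserve
orientation. A {\sl fixed point} of a group is a point fixed by all its
elements. A {\sl monotone} map is weakly increasing or weakly decreasing. Two
actions on $\R$ without fixed points are {\sl semiconjugate} if there is a
monotone equivariant map between them. A subgroup then has a fixed point in
one action if and only if it has one in the other. A nontrivial countable
ordered group has a {\sl realisation}, which is an action on $\R$ without
fixed points such that $\alpha<\beta$ if and only if $\alpha(0)<\beta(0)$. See
\cite{DNR,Ghys} for these notions.

We regard $B_k$ as the subgroup of $B_n$ on the first $k$ strings. The shift
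$\shift$ sends $\s_i$ to $\s_{i+1}$, and $\Delta_k$ is the half twist. Put
$H_k=\langle\s_2,\ldots,\s_{k-1}\rangle$. The commutator subgroups $B_k'$ and
$H_k'$ consist of the elements with $e=0$. A braid is {\sl $\s_1$--positive}
if it is given by a word containing $\s_1$ but not $\s_1\inv$, and
{\sl $\s_1$--negative} if its inverse is $\s_1$--positive. We use two known
results. For the first see \cite{D,FGRRW}, and for the second
\cite{Laver,Wiest}.

\begin{Dthm}
Each element of $B_k$ is $\s_1$--positive, or is $\s_1$--negative, or lies in
$H_k$, and these cases are exclusive.
\end{Dthm}

\begin{Sthm}
No conjugate of a generator $\s_i$ is $\s_1$--negative.
\end{Sthm}

Order $A_k=B_k/H_k$ by putting $\alpha H_k<\beta H_k$ when $\alpha\inv\beta$ is
$\s_1$--positive. By \cite{FGRRW} this is the set of first curves of curve
diagrams, ordered by the side to which they branch off. The subword property
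says that $\s_ia\ge a$ for all $a\in A_k$. Put
$$a_1=H_k,\qquad a_i=\s_{i-1}\cdots\s_1a_1\quad(2\le i\le k).$$
Then $a_1<a_2<\cdots<a_k=\Delta_ka_1<\Delta_k^2a_1$. The $a_i$ are disjoint
arcs from the base point to the $k$ holes, so $B_k$ acts faithfully on $A_k$.
For $k\ge3$ the subgroup $B_k'$ acts transitively. The points
$\Delta_k^{2d}a_1$ ($d\in\Z$) are unbounded in both directions.

\begin{lemma}\label{line}
Let $k\ge4$. The Dedekind completion $L_k$ of $A_k$ is a line, and every orbit
of $B_k'$ in it is dense. The fixed points of $H_k'$ in $L_k$ are the points
$\Delta_k^{2d}a_1$.
\end{lemma}

\begin{proof}
Let $I$ be the set of $a\in A_k$ with $a_1<a<\Delta_k^2a_1$. Cutting a
$\s_1$--positive word after its first $\s_1$ shows that each $a\in I$ satisfies
$a\ge ha_2$ for some $h\in H_k$. In the same way
$a\le h'\Delta_k^2\s_1\inv a_1$ for some $h'\in H_k$. The identity
$$\Delta_k^2=\shift(\Delta_{k-1}^2)\,\s_1\s_2\cdots\s_{k-1}\s_{k-1}\cdots\s_2\s_1$$
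shows that $\Delta_k^2\s_1\inv a_1\in H_ka_2$. Also $H_ka_2=H_k'a_2$, because
$\s_3$ fixes $a_2$. So every point of $I$ lies between two points of the orbit
$H_k'a_2\subseteq I$. This orbit contains $a_2\ne a_3$, so it has no least or
greatest point.

Thus $a_1$ has no immediate successor. By transitivity $A_k$ is densely
ordered, so $L_k$ is a line. Moreover $H_k'$ fixes nothing strictly between
$a_1$ and $\Delta_k^2a_1$, which gives the last assertion. Hence the closure of
any orbit of $H_k'$ meets $A_k$, and the closure of any orbit of $B_k'$
contains $A_k$.
\end{proof}

Conjugating by $\Delta_k$, we see that the fixed points of $B_{k-1}'$ in $L_k$
are the points $\Delta_k^{2d}a_k$.

For $k\ge4$, we call an action of $B_k$ or $B_k'$ on $\R$ {\sl standard} if
there is a monotone equivariant map $\phi\co\R\to L_k$. Such a map has dense
image, so it is continuous, onto and proper. The next lemma is the dynamical
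form of the familiar argument that Dehornoy's theorem determines the ordering.

\begin{lemma}[Recognition lemma]\label{recog}
Let $G$ be $B_k$ with $k\ge3$, or $B_k'$ with $k\ge4$. Suppose that $G$ acts on
$\R$ without fixed points and that $G\cap H_k$ fixes $p$. Then
$\beta a_1\mapsto\beta p$ $(\beta\in G)$ is a strictly monotone map
$A_k\to\R$. If $k\ge4$ the action is standard, with $\phi(p)=a_1$.
\end{lemma}

\begin{proof}
Put $u=\s_1$ if $G=B_k$, and $u=\s_1\s_3\inv$ if $G=B_k'$. A $\s_1$--positive
element of $G$ has the form $h_0uh_1\cdots uh_r$ with $r\ge1$ and $h_i\in H_k$.
We may assume that each $h_i$ lies in $G$, since in the second case powers of
$\s_3$ can be passed across $u$. So $u$ and $G\cap H_k$ generate $G$, and
$up\ne p$. Say $up>p$. Then every $\s_1$--positive element of $G$ moves $p$ up,
which proves the first assertion. The orbit of $p$ is unbounded in both
directions, and we put $\phi(x)=\sup\{\beta a_1:\beta\in G,\ \beta p<x\}$.
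\end{proof}

\begin{lemma}\label{unique}
Let $k\ge4$. Any two monotone $B_k'$--equivariant maps $\phi,\phi'\co\R\to L_k$
satisfy $\phi'=\Delta_k^{2d}\phi$ for a unique $d\in\Z$.
\end{lemma}

\begin{proof}
An endpoint $p$ of $\phi\inv(a_1)$ is fixed by $H_k'$, so
$\phi'(p)=\Delta_k^{2d}a_1$ for some $d$. Then $\phi'$ and $\Delta_k^{2d}\phi$
agree on the orbit of $p$. They are monotone and send this orbit to a dense
set, so they agree everywhere.
\end{proof}

\section{The three types of action}

\begin{theorem}\label{comm}
Let $n\ge5$ and let $B_n'$ act on $\R$ without fixed points. Then either the
action is standard, or its restriction to $B_{n-1}'$ is standard, but not
both.
\end{theorem}

Everything rests on the following fixed point property.

\begin{prop}\label{key}
Let $n\ge5$. In any action of $B_n'$ on $\R$, the elements $\s_i\s_{n-1}\inv$
$(1\le i\le n-3)$ have a common fixed point.
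\end{prop}

Theorem \ref{comm} is deduced as follows. The subgroup $H_n'$ is conjugate in
$B_n'$ to $B_{n-1}'$. If it has a fixed point, the action is standard by the
recognition lemma, and conversely. Suppose it has none. The group generated by
the elements in the proposition contains $B_{n-2}'$, which is conjugate in
$B_n'$ to $H_{n-1}'$. So $H_{n-1}'$ has a fixed point, and the recognition lemma
applies to $B_{n-1}'$.

\begin{proof}[Proof of proposition \ref{key}]
We use induction on $n$. Let $B_{n-2}$ act through the homomorphism
$\s_i\mapsto\s_i\s_{n-1}\inv$, and suppose that it has no fixed point.

In this action $H_{n-2}$ does have a fixed point. For $n\ge6$ this is the
induction hypothesis applied to $\shift(B_{n-1}')$. For $n=5$ we need a fixed
point of $\s_2\s_4\inv$. This element is conjugated to its inverse by
$\shift(\Delta_4)\s_2^{-6}\in B_5'$, so it cannot move all points in the same
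direction.

By the recognition lemma there is an orbit ordered like $A_{n-2}$, after
reversing $\R$ if necessary. Let $M$ be its closure. By the subword property,
$\s_i\s_{n-1}\inv x\ge x$ for all $x\in M$ and $i\le n-3$.

Now arrange the generators in a cycle. Put $\delta=\s_1\cdots\s_{n-1}$ and
$\s_n=\delta\s_{n-1}\delta\inv$, so that $\delta\s_i\delta\inv=\s_{i+1}$ with
indices modulo $n$. For $i-j\not\equiv0,\pm1$ put $b_{ij}=\s_i\s_j\inv$. The
element $g_j=\delta^{j+1}\s_{n-1}^{-(j+1)(n-1)}$ of $B_n'$ conjugates the
elements $b_{i,n-1}$ to the elements $b_{ij}$. So for each $j$ the elements
$b_{ij}$ have no common fixed point. They preserve the closed set $M_j=g_jM$,
which is unbounded in both directions, and
$$b_{ij}x\ge x\quad\hbox{for all }x\in M_j.$$

Fix a point $x_0$ which is moved up by some $b_{ij}$. For each such pair
$(i,j)$ consider the component of $\{x:b_{ij}x>x\}$ containing $x_0$. There are
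finitely many pairs, so we can choose $(i,j)$ such that this component $U$ is
maximal. Since $b_{ij}=b_{ji}\inv$, it moves no point of $M_i$ up. So $U$ lies
in a complementary interval $(u,v)$ of $M_i$. Some $b_{li}$ moves $u$, and it
must move $u$ up to a point of $M_i$. Hence $b_{li}u\ge v$, and $b_{li}$ moves
every point of $[u,v]$ up. This contradicts the maximality of $U$.
\end{proof}

From now on we write $z=\Delta_{n-1}^2$ and
$\gamma=\Delta_n^2z\inv=\s_{n-1}\cdots\s_1\s_1\cdots\s_{n-1}$. The braid $\gamma$
commutes with $B_{n-1}$. Since
$\s_{n-1}\inv\gamma\s_{n-1}\inv=z\Delta_{n-2}^{-2}$, we have
\begin{equation}\label{lantern}
(\s_{n-1}\inv\gamma)^2=\Delta_n^2\Delta_{n-2}^{-2}.
\end{equation}

\begin{theorem}\label{main}
Let $n\ge5$ and let $B_n$ act on $\R$ without fixed points. Exactly one of the
following holds.
\begin{itemize}
\item[\rm(a)] $B_n'$ has a fixed point, and the action is semiconjugate to
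$\beta x=x+e(\beta)$.
\item[\rm(b)] There are a monotone map $\phi\co\R\to L_n$ and an integer $j$
such that $\phi(\beta x)=\Delta_n^{2je(\beta)}\beta\phi(x)$ for all
$\beta\in B_n$.
\item[\rm(c)] There are a monotone map $\phi\co\R\to L_{n-1}$ and integers $j$
and $m\ge2$ such that
$$\phi(\beta x)=z^{je(\beta)}\beta\phi(x)\quad(\beta\in B_{n-1}),\qquad
\phi(\Delta_n^2x)=z^{m+jn(n-1)}\phi(x).$$
\end{itemize}
\end{theorem}

\begin{proof}
If $B_n'$ fixes $p$, then $\beta\s_1^ip=\s_1^{i+e(\beta)}p$ and the orbit of $p$
is unbounded, which gives (a). Otherwise theorem \ref{comm} gives a monotone
$B_k'$--equivariant map $\phi\co\R\to L_k$ for exactly one $k\in\{n-1,n\}$.
For $\beta\in B_k$ the map $\beta\inv\phi\beta$ is another such map, so it
equals $\Delta_k^{2\chi(\beta)}\phi$ by lemma \ref{unique}. Here $\chi$ is a
homomorphism, so $\chi=je$ for some $j$. If $k=n$ we have (b). If $k=n-1$ the
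same lemma gives $\phi\Delta_n^2=z^d\phi$ for some $d$. Put $m=d-jn(n-1)$. It
remains to show that $m\ge2$. We may assume that $\phi$ is increasing.

If $d=0$, then $\Delta_n^2$ preserves the fibres of $\phi$ and so fixes a point.
This point is fixed by its roots $\delta$ and $\delta\s_1$, which generate $B_n$.
So $d\ne0$.

Let $Z$ be the set of common fixed points of the $\s_i\s_1\inv$ with
$3\le i\le n-1$. It is nonempty by proposition \ref{key}, and invariant under
$\s_1$ and $\Delta_n^2$. Using $\s_1^d\Delta_n^{-2j}$ we see that the closed set
$\phi(Z)$ is invariant under $\s_1^d$. The orbits of $\s_1$ in $L_{n-1}$ are
bounded, so $\s_1$ fixes $\xi=\phi(p)$ for some $p\in Z$. Then every generator
of $B_{n-1}$ other than $\s_2$ fixes $\xi$. As $z$ is a product of generators
and $z\xi>\xi$, we have $\s_2\xi>\xi$. Define
$$S=\{\beta\in B_n:\ \beta\s_1^ip\ge\s_1^{i+e(\beta)}p\ \hbox{ for all }i\in\Z\}.$$
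This set is closed under products and contains $\s_i^{\pm1}$ for $i\ne2$.

Let $\beta\mapsto\bar\beta$ be the retraction of
$B_{n-1}\times\langle\Delta_n^2\rangle$ onto $B_{n-1}$ which sends $\Delta_n^2$ to
$z^m$. For $\beta$ in this group, $\phi$ sends the two sides of the inequality
defining $S$ to $z^N\bar\beta\xi$ and $z^N\xi$, where $N=j(i+e(\beta))$. So
$\beta\in S$ if $\bar\beta\xi>\xi$, and $\beta\notin S$ if $\bar\beta\xi<\xi$.

In particular $\s_2\in S$, and so $\gamma\in S$. As $\bar\gamma=z^{m-1}$, this
gives $m\ge1$. Suppose that $m=1$. Then $\s_2\gamma\inv\in S$, and by
(\ref{lantern}) the set $S$ contains
$$w=(\s_2\gamma\inv\s_{n-1})^2=\s_2^2\Delta_{n-2}^2\Delta_n^{-2}.$$
But $\s_2^2\Delta_{n-2}^2$ lies in $B_{n-2}$, which has bounded orbits in
$L_{n-1}$. So $\bar w^{\,i}\xi<\xi$ for large $i$, a contradiction.
\end{proof}

\begin{cor}\label{inj}
For $n\ge5$, a homomorphism from $B_n$ to an orderable group either has cyclic
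image or is injective on $B_{n-1}$.
\end{cor}

\begin{proof}
Suppose that the image is not cyclic, and let $N$ be the kernel. Apply theorem
\ref{comm} to a realisation of the image of $B_n'$. The action on $L_k$ is
faithful, so $N\cap B_{n-1}'$ is trivial, and hence $N\cap B_{n-1}$ is central
in $B_{n-1}$. If it were nontrivial it would contain a power of
$\s_1\cdots\s_{n-2}$. The image is torsion-free, so it would contain this
non-central braid itself.
\end{proof}

\section{Natural orderings}

Call a sequence of orderings of the groups $B_n$ {\sl natural} if the inclusion
and the shift $B_n\to B_{n+1}$ both preserve order. Dehornoy's ordering is
natural. So is its mirror image under $\s_i\mapsto\s_{n-i}$, and so are the
reverses of these two. Each of the four gives two more, in which we compare
$e$ or $-e$ first and use the given ordering to break ties.

\begin{theorem}\label{natural}
These twelve are the only natural orderings of the braid groups.
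\end{theorem}

\begin{proof}
Say that $\xi\in L_k$ is a {\sl base point} for an ordering of $B_k'$ if
$\beta\mapsto\beta\xi$ is monotone. Such a map extends equivariantly to the
realisation. So by lemma \ref{unique} a base point, if there is one, is unique
up to powers of $\Delta_k^2$. Fix a natural ordering. By theorem \ref{comm},
$B_k'$ has a base point for infinitely many $k$.

\medskip
{\bf Claim}\quad If $k\ge6$ and $B_k'$ has a base point, then for $l=k$ or
$l=k-1$ the group $B_l'$ has base point $a_1$ or $a_l$.
\medskip

Let $\xi$ be the base point. The mirror image ordering has base point
$\Delta_k\inv\xi$, so we may assume that $a_1<\xi<a_k$. The subgroups $B_{k-1}$
and $\shift(B_{k-1})$ act without fixed points on the intervals
$(\Delta_k^{-2}a_k,a_k)$ and $(a_1,\Delta_k^2a_1)$ respectively. Apply the
recognition lemma, with $p=a_1$ and $p=a_2$. We obtain increasing equivariant
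maps $\lambda$ and $\rho$ from these intervals to $L_{k-1}$, with
$$\lambda(a_i)=a_i=\rho(a_{i+1})\qquad(1\le i\le k-1).$$
By naturality both $\lambda(\xi)$ and $\rho(\xi)$ are base points for
$B_{k-1}'$. So $\lambda(\xi)=c^d\rho(\xi)$ for some $d$, where
$c=\Delta_{k-1}^2$.

Suppose that $a_i\le\xi\le a_{i+1}$ with $2\le i\le k-2$. Then
$\lambda(\xi)\in[a_i,a_{i+1}]$ and $\rho(\xi)\in[a_{i-1},a_i]$, so both equal
$a_i$. Repeating the construction for $B_{k-1}'$ gives the two base points
$a_i$ and $a_{i-1}$ for $B_{k-2}'$, which is impossible.

Suppose that $\xi<a_2$. Then $\rho(\xi)\le a_1\le\lambda(\xi)\le a_2$, so
$d\ge0$. We show that $\lambda(\xi)=a_1$. This is clear if $d=0$. If $d\ge1$,
put $u=\shift(c)\inv a_k$. Then
$\rho(\xi)\le c\inv a_2<\rho(u)<a_1$, so $\xi<u<a_2$. Now $H_{k-1}$ fixes $u$,
hence it fixes $\lambda(u)\in[a_1,a_2]$. By lemma \ref{line} we get
$\lambda(u)=a_1$, and so $\lambda(\xi)=a_1$.

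If $\xi>a_{k-1}$, the same argument with $u=ca_1$ gives $\rho(\xi)=a_{k-1}$.
This proves the claim.

After taking the mirror image and the reverse if necessary, we may therefore
assume that every $\s_1$--positive element of $B_l'$ is positive, for
arbitrarily large $l$. Using the shift, we see that the ordering agrees with
Dehornoy's on every $B_n'$.

Now apply theorem \ref{main} to the realisation of $B_n$. Case (c) does not
occur, because $B_{n-1}'$ is bounded in $B_n'$ for Dehornoy's ordering. In case
(a) the ordering compares $e$ or $-e$ first. In case (b) the map $\phi$ is
increasing and we may take $\phi(0)=a_1$. If $j=0$, all $\s_1$--positive braids
are positive, and we have Dehornoy's ordering. If $j\ne0$, the ordering of
$H_n=\shift(B_{n-1})$ compares $je$ first. So for every $n$ the ordering of
$B_{n-1}$ is one of those listed.
\end{proof}

\section{Cone actions}

Every action of $B_n$ on the circle lifts to the line. Indeed, commuting
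homeomorphisms have commuting lifts \cite{Ghys}. Given a lift of $\s_i$, there
is a unique lift of $\s_{i+1}$ which satisfies the braid relation with it. So
theorem \ref{main} also applies to actions on the circle.

We write $T$ for the deck translation and $\tau$ for the translation number.
Recall that $|\tau(fg)-\tau(f)-\tau(g)|\le1$ \cite{Ghys}. Put
$\delta'=\s_{n-1}\cdots\s_1$.

\begin{lemma}\label{order}
Let $n\ge5$ and $m\ge2$. Let $B_n/\langle\Delta_n^2\rangle$ act on the circle so
that $\s_1$ has a fixed point, $\delta'$ has rotation number $\pm1/n$ and $z$
has rotation number $\pm1/m$. Then the lift in which $\s_1$ has a fixed point
is a cone action of order $m$, with $j=0$ and $\Delta_n^2=T^{\pm1}$.
\end{lemma}

\begin{proof}
The lift of $z$ has no fixed point, so theorem \ref{main} applies. Since $\s_1$
has a fixed point, case (a) is excluded and $j=0$. Case (b) is excluded because
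$z$ fixes $a_n\in L_n$. So we are in case (c).

By lemma \ref{unique}, $\phi T=z^d\phi$ for some $d\ne0$. We orient $\R$ so that
$d>0$. Then $\tau(z)=1/d$, so $d=m$. Write $\Delta_n^2=T^r$. The order of the
action is $rm$, so $r\ge1$. We have $\tau(\gamma)=r-1/m$, and (\ref{lantern})
gives $\tau(\s_{n-1}\inv\gamma)=r/2$. Hence $r/2-1/m\le1$ and $r\le3$. Finally
$(\delta')^n=\Delta_n^2$ gives $r\equiv\pm1$ modulo $n$. So $r=1$.
\end{proof}

For $2\le m\le\infty$ take a regular hyperbolic $n$--gon with angles $\pi/m$ and
vertices $v_1,\ldots,v_n$. The products of the reflections in consecutive sides
generate a Fuchsian group
$$\Lambda_m=\langle x_1,\ldots,x_n\mid x_1\cdots x_n=1,\ x_i^m=1\rangle,$$
in which $x_i$ fixes $v_i$. For $m=\infty$ the $x_i$ are parabolic and the
relations $x_i^m=1$ are omitted. Let $B_n$ act on $\Lambda_m$ by Artin's rule:
$\s_i$ sends $x_i$ to $x_ix_{i+1}x_i\inv$, sends $x_{i+1}$ to $x_i$, and fixes
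the other generators. By Nielsen's classical construction these automorphisms
act on the circle at infinity, and conjugation by $g$ acts as $g$.

The generator $\s_1$ fixes the infinite limit set of
$\langle x_3,x_4,x_5\rangle$ pointwise, so the action preserves orientation.
The braid $\delta'$ permutes the $x_i$ cyclically, so it acts as a rotation of
the polygon through $\pm2\pi/n$. In particular $\Delta_n^2$ acts trivially. The
braid $z$ acts as $x_1\cdots x_{n-1}=x_n\inv$, which for finite $m$ is a
rotation through $\pm2\pi/m$. Lemma \ref{order} now gives:

\begin{theorem}\label{orb}
For $n\ge5$ the group $B_n$ has a cone action of each order $m\ge2$. In this
action $\Delta_{n-1}^{2m}$ and $\Delta_n^2$ act in the same way.
\end{theorem}

\section{Cone actions with holonomy}

\begin{theorem}\label{wild}
Let $n\ge5$. For all sufficiently large $m$ there are $2^{\aleph_0}$ cone
actions of $B_n$ of order $m$, no two of which are semiconjugate.
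\end{theorem}

Each such action gives an ordering: compare the images of a point, and break
ties by Dehornoy's ordering.

To prove the theorem we start from $m=\infty$ and fill in the cusps. We do not
declare $m$ turns about a cusp to be trivial. They are made to act by a
homeomorphism $h$, the {\sl holonomy}, which we have much freedom to choose.
The bookkeeping is modelled on Behrstock's inequality \cite{Beh} and on the
rotating families of \cite{DGO}.

\sh{Winding numbers}

Put $F=\Lambda_\infty$ and let $C$ be its circle at infinity. The group
$\Gamma=B_n/\langle\Delta_n^2\rangle$ embeds in $\operatorname{Aut}(F)$
\cite{FM}. It contains $F$, as the group of inner automorphisms, and it acts
transitively on the {\sl cusps}, ie the parabolic fixed points in $C$.

For a cusp $y$, let $t_y$ be the generator of its stabiliser in $F$ which moves
$C\setminus\{y\}$ positively. Choose upper half plane coordinates with
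$y=\infty$ and $t_y(a)=a+1$, and put $W_y(a,b)=b-a$. For $g\in F$ we have
$W_{gy}(ga,gb)=W_y(a,b)$. For $g\in\Gamma$ the two sides differ by less than
$1$, because $t_{gy}=gt_yg\inv$.

By Shimizu's lemma \cite{Shi} the open horoballs of height $1$ at the cusps are
disjoint. Equivalently, for distinct cusps $y,y'$ and any third point $a$,
\begin{equation}\label{shim}
|W_y(y',a)|\cdot|W_{y'}(y,a)|\le1.
\end{equation}
This has two consequences, for distinct cusps $y,y'$ other than $a,b$.
\begin{itemize}
\item[(W1)] If $|W_y(a,b)|>2$, then $|W_{y'}(a,y)|<1$ or $|W_{y'}(y,b)|<1$.
\item[(W2)] If also $|W_{y'}(a,b)|>2$ then, after exchanging $y$ and $y'$ if
necessary, $|W_{y'}(a,y)|<1$ and $|W_y(y',b)|<1$. We then say that $y$
{\sl precedes} $y'$.
\end{itemize}
For (W1), note that one of $|W_y(a,y')|$, $|W_y(y',b)|$ exceeds $1$. For (W2),
apply (\ref{shim}) once more.

The {\sl depth} $D(a,b)$ is the supremum of $|W_y(a,b)|$ over all cusps
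$y\ne a,b$. The geodesic $ab$ reaches height $|W_y(a,b)|/2$ at $y$. So the depth
is finite if each of $a,b$ is a cusp or a fixed point of a hyperbolic element.

Let $\Gamma_0$ be the stabiliser of $v_n$ in $\Gamma$. The next lemma is a
version of the geodesics of finite type in \cite{SW}.

\begin{lemma}\label{wander}
There is an open interval $J\subset C$ with $gJ\cap J=\emptyset$ for all
$g\in\Gamma_0\setminus\{1\}$.
\end{lemma}

\begin{proof}
For a cusp $y\ne v_n$ put $N=D(v_n,y)$ and
$V=\{y\}\cup\{a:|W_y(v_n,a)|>N+10\}$. We claim that $gy=y$ whenever
$g\in\Gamma_0$ and $gV$ meets $V$. Otherwise apply (W2) to $y$ and $gy$, with
$a=v_n$ and $b\in V\cap gV$. It shows that $D(v_n,y)$ or $D(v_n,gy)$ exceeds
$N+8$, whereas both are at most $N+1$.

Now choose nested intervals $J_1\supset\cdots\supset J_{n-1}=J$, where $J_r$ is a
neighbourhood with this property of a cusp
$x_1^{N_1}\cdots x_{r-1}^{N_{r-1}}v_r$. This is possible because
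$x_r^Nv_{r+1}\to v_r$ as $N\to\infty$. If $gJ$ meets $J$, then inductively $g$
fixes $v_r$ and commutes with $x_r$ for all $r<n$. So $g=1$.
\end{proof}

\sh{The holonomy}

Choose a Schottky subgroup $\Sigma\subset F$ of rank two, without parabolics,
whose limit set $\Omega$ lies in $J$. Choose disjoint open intervals
$U_1,U_2,\ldots\subset J$, each meeting $\Omega$, such that the endpoints of
$U_k$ are the fixed points of some $c_k\in\Sigma$. Let $Q$ be the closure of the
union of the $\Gamma_0$--orbits of these endpoints.

Fix any subset $E\subseteq\N$. Let $h$ be equal to $gc_kg\inv$ on $gU_k$, for
$g\in\Gamma_0$ and $k\in E$, and to the identity elsewhere. By lemma
\ref{wander} this is a homeomorphism of $C$ which commutes with $\Gamma_0$. For a
cusp $y=gv_n$ put
$$Q_y=gQ,\qquad f_y=t_y^{-m}\,ghg\inv.$$
Then $f_{gy}=gf_yg\inv$ for all $g\in\Gamma$. The map $f_y$ agrees with
$t_y^{-m}$ on $Q_y$, and with some element of $F$ on each component of
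$C\setminus Q_y$.

Let $o$ be a fixed point of $x_1x_2$, so that $\s_1o=o$. Let $o'$ be an endpoint
of $U_1$, and put $X=\Gamma o\cup\Gamma o'$. Choose a finite symmetric generating
set $\mathcal S\ni1$ such that $\Gamma$ is presented by the relations $ss'=s''$
which hold between elements of $\mathcal S$. We include in $\mathcal S$ the
elements $\s_1$ and $t_{v_n}$, the powers of $\delta'$ and generators of
$\Sigma$.

Since $\Sigma$ is convex cocompact, there is $K\ge2$ such that $D(a,b)\le K-1$
for all $a,b\in\Omega\cup\mathcal So\cup\{v_n\}$. Translating and taking
closures, we find that for distinct cusps $y,y'$
\begin{equation}\label{small}
y'\notin Q_y\quad\hbox{and}\quad|W_{y'}(y,q)|\le K\ \hbox{ for all }q\in Q_y.
\end{equation}
None of these choices depends on $m$ or $E$. {\sl We assume from now on that}
$m\ge1000K$.

We call $|W_y(o,\xi)|$ the {\sl winding} of $\xi$ at $y$. A point $\xi\in X$ has
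winding greater than $K+1$ at only finitely many cusps. To see this, let
distinct cusps $y_i$ converge to $u$. Their horoballs shrink to $u$, so
$W_{y_i}(a,b)\to0$ for $a,b\ne u$. If $u\ne o$, choose $a\ne u$ with
$D(a,\xi)\le K$, in a translate of $\Omega$. If $u=o\ne\xi$, choose
$a\in\Omega\setminus\{o\}$. In either case, splitting $W_{y_i}(o,\xi)$ at $a$
bounds the upper limit of the windings by $K$.

A {\sl window} at $y$ is an interval $[q,t_y^mq)\subset C\setminus\{y\}$ with
$q\in Q_y$. It is a fundamental domain for $f_y$. A {\sl cutting} $\omega$ is a
choice of a window $V_y=[q_y,t_y^mq_y)$ at each cusp, such that
$|W_y(o,q_y)+m/2|\le2K$. Put $X_\omega=X\cap\bigcap_yV_y$. We shall make $\Gamma$
act on this set by means of the following proposition.

\begin{prop}\label{recut}
For any two cuttings there is a map
$\Phi_{\omega',\omega}\co X_\omega\to X_{\omega'}$, such that
\begin{itemize}
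\item[\rm(1)] $\Phi_{\omega',\omega}$ is the identity on $X_\omega\cap X_{\omega'}$,
\item[\rm(2)] $\Phi_{\omega'',\omega'}\Phi_{\omega',\omega}=\Phi_{\omega'',\omega}$,
\item[\rm(3)] $\Phi_{s\omega',s\omega}\,s=s\,\Phi_{\omega',\omega}$ if
$s\in\mathcal S$ and $s\omega$, $s\omega'$ are cuttings,
\item[\rm(4)] $\Phi_{\omega',\omega}$ preserves cyclic order.
\end{itemize}
\end{prop}

\sh{Routes and flips}

A {\sl route} is a sequence $o=y_0,y_1,\ldots,y_r,y_{r+1}=\xi\in X$, where
$y_1,\ldots,y_r$ are cusps, such that the {\sl turns}
$\theta_i=W_{y_i}(y_{i-1},y_{i+1})$ are defined and $|\theta_i|\ge m/5$.

\begin{lemma}\label{route}
A route has the following properties.
\begin{itemize}
\item[\rm(i)] If $j<i<l$, then $|W_{y_i}(y_j,y_{i-1})|<1$ and
$|W_{y_i}(y_{i+1},y_l)|<1$. In particular $|W_{y_i}(o,\xi)-\theta_i|<2$.
\item[\rm(ii)] At a cusp off the route, $\xi$ has winding at most
$2+\max_iD(y_i,y_{i+1})$.
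\item[\rm(iii)] For $1\le i<r$, the points $y_{i+1},\ldots,y_{r+1}$ lie in one
component of $C\setminus Q_{y_i}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from (\ref{shim}) by induction on $i-j$ and on $l-i$. For (ii),
let $y$ be off the route. By (W1), each $i$ has $|W_y(o,y_i)|<1$ or
$|W_y(y_i,\xi)|<1$. So the first holds for some $i$ and the second for $i+1$.
For (iii), the points lie in the arc
$\{y_{i+1}\}\cup\{a:|W_{y_{i+1}}(y_i,a)|>K\}$, which misses $Q_{y_i}$ by
(\ref{small}).
\end{proof}

To {\sl flip} a route at $i$, apply $f_{y_i}$ to $y_{i+1},\ldots,y_{r+1}$ if
$\theta_i>0$, and apply $f_{y_i}\inv$ if $\theta_i<0$. By (iii) these points are
moved by a single $g\in F$. There is $q\in Q_{y_i}$ with
$|W_{y_i}(q,y_{i+1})|\le1$ and $gq\in Q_{y_i}$. Since $gq$ also lies in
$Q_{gy_i}$, (\ref{small}) gives $D(y_i,gy_i)\le2K$. If $gy_i\ne y_i$ it also gives
$|W_{gy_i}(y_i,gy_{i+1})|\le K+1$. So a flip has the following effects.
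\begin{itemize}
\item[-] The turn $\theta_i$ changes by $\mp m$, with error at most $1$.
\item[-] The turn $\theta_{i+1}$ changes by at most $2K$.
\item[-] The depth $D(y_i,y_{i+1})$ grows by at most $2K$.
\end{itemize}
The other turns, and the other depths of consecutive pairs, are unchanged.

\begin{proof}[Proof of proposition \ref{recut}]
Let $\xi\in X_\omega$. A {\sl route for} $\xi$ is one ending at $\xi$ which
contains every cusp where $\xi$ has winding at least $2m/5$, and no cusp where
it has winding less than $m/4$. Any set of cusps between these two extremes is
finite, and can be listed so that each precedes the next. It then forms a
route for $\xi$, and by (i) the order is unique. If the omitted windings are at
most $M$, then $D(y_i,y_{i+1})\le M+2$ by (W1) and (i).

Flip such a route at some of its indices, each at most once. A turn is affected
by at most two flips, so we always have a route. A flip reverses the sign of
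its turn, so it is an involution. By (iii) and the relation
$f_{gy}=gf_yg\inv$, flips at different indices commute. We thus obtain a
{\sl cube} of $2^r$ routes.

\medskip
{\bf Claim 1}\quad Exactly one route in the cube ends in $X_{\omega'}$.
\medskip

Let $V_y'$ be the windows of $\omega'$. For any route in the cube, (ii) shows
that the windings off the route are at most $2m/5+2K+4$. So only the cusps on
the route matter. By (iii), whether the endpoint lies in $V'_{y_i}$ depends only
on the choices at the indices $1,\ldots,i$. Suppose that the first $i-1$ choices
have been made. The two candidates for $y_{i+1}$ are consecutive points of an
$f_{y_i}$--orbit, on opposite sides of $o$. The window is a fundamental domain
containing $o$, so it contains exactly one of them. This proves claim 1.

Define $\Phi_{\omega',\omega}(\xi)$ to be the endpoint of this route. It does not
depend on the route chosen for $\xi$, since each cube is a face of the cube of
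the largest route. Property (1) is clear. For (2) and (3), use the route formed
by the cusps with winding at least $m/3$. By the estimates above, the route
selected in claim 1 is a route for $\Phi_{\omega',\omega}(\xi)$. It has the same
cube, which gives (2). An element $s\in\mathcal S$ changes windings by at most
$K$. So, after replacing $so$ by $o$, it carries this cube to the cube of a
route for $s\xi$. This gives (3).

For (4), take three distinct points of $X_\omega$. We move them to their images
in steps. At each stage, each point will have had its prescribed flips made
along an initial part of its route. Its windings are then at most $m/2+6K$.

If one of the points, say $\xi$, is not yet in $X_{\omega'}$, let $y$ be the
first cusp on its route with $\xi\notin V_y'$. The step consists of replacing
each of the three points by its $f_y$--translate in $V_y'$.

If another point $\eta$ is moved, then $y$ is the first such cusp for $\eta$
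too. Indeed, suppose that $\eta\notin V'_{y'}$ for an earlier cusp $y'$. Then
$|W_y(o,y')|<1$, so (\ref{small}) puts $\xi$ and $\eta$ in one component of
$C\setminus Q_{y'}$. So $\xi\notin V'_{y'}$, contrary to the choice of $y$. Thus
each step leads to a new stage, and the process ends at the three images.

\medskip
{\bf Claim 2}\quad At each stage, any two of the three points lie in a common
window at every cusp.
\medskip

This holds at the start. Let a step at $y$ take $\xi,\eta$ to $\xi',\eta'$, with
$\xi'\ne\xi$, and let $y'\ne y$. If $\xi'$ or $\eta'$ has winding less than $m/4$
at $y'$, then $|W_{y'}(\xi',\eta')|<m-1$ and there is a common window. Otherwise
apply (W2) with $a=o$ and $b=\xi'$.

If $y'$ precedes $y$, consider the arc of points with winding at least $m/4$ at
$y$, together with $y$ itself. It misses $Q_{y'}$ by (\ref{small}). The step
moves points only within this arc, so the old window at $y'$ still serves.

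If $y$ precedes $y'$, then in the same way $\xi'$ and $\eta'$ lie in one component
of $C\setminus Q_y$. A common window for $\xi$ and $\eta$ at $y$ contains just one
$f_y$--translate of this component. So both points were moved by the same
$g\in F$. Now apply $g$ to a common window for $\xi,\eta$ at $g\inv y'$. This
proves claim 2.

By claim 2, the three points lie in a single window at $y$ before the step at
$y$. The step therefore only changes the fundamental domain of the circle
$(C\setminus\{y\})/\langle f_y\rangle$, and it preserves their cyclic order.
\end{proof}

\begin{proof}[Proof of theorem \ref{wild}]
Choose a cutting $\omega$ with $|W_y(o,q_y)+m/2|\le1$ for all $y$. Then
$s\omega$ is a cutting for each $s\in\mathcal S$. For $\xi\in X_\omega$ put
$$s*\xi=\Phi_{\omega,s\omega}(s\xi).$$
By (2) and (3) this respects the relations $ss'=s''$. So $\Gamma$ acts on the
countable set $X_\omega$, and it preserves the cyclic order by (4). Embed
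$X_\omega$ in a circle so that the action extends; see \cite{DNR,Ghys}.

By (1), $s*\xi=s\xi$ whenever $s\xi\in X_\omega$. So $\s_1$ fixes $o$, the
rotation number of $\delta'$ is $\pm1/n$, and $\Sigma$ acts on $\Sigma o'$ as it
does in $C$.

Put $t=t_{v_n}=z^{\pm1}$ and let $\eta\in\Sigma o'$. Note that $h\eta$ also lies
in $\Sigma o'$. The points $t^i\eta$ and $t^ih\eta$ have winding at most $2K$ at
every cusp other than $v_n$. So on those which lie in $V_{v_n}$, the new action
of $t$ is the old one, followed by $t^{-m}h$ if the point has left the window.
Hence
$$t^m*\eta=h\eta.$$
Taking $\eta=o'$, we see that $t$ has rotation number $1/m$. By lemma \ref{order}
the action lifts to a cone action of order $m$, with $\Delta_n^2=T^{\pm1}$.

It remains to recover $E$ from the semiconjugacy class. For each $k$ choose an
interval $I_k\subset U_k$, with endpoints in $\Sigma o'$, which is disjoint from
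$c_kI_k$ and whose interior meets $\Omega$. Choose $u_k\in\Sigma$ with both fixed
points in this interior. The $u_k$--orbit of $o'$ leaves $I_k$, runs round the
circle and returns to $I_k$, and it is the same in the old and new actions. So
in the new action all fixed points of $u_k$ lie between the endpoints of $I_k$.

If $k\in E$, then $t^m$ moves this arc off itself. If $k\notin E$, then $t^m$
fixes $u_k^io'$ for large $i$, and hence fixes their limit. Thus $k\notin E$ if
and only if $t^m$ and $u_k$ have preimages in $B_n$ with a common fixed point in
$\R$. This condition is invariant under semiconjugacy.
\end{proof}

\section{Counterexamples}

\sh{Three and four strings}

Theorems \ref{comm} and \ref{main} fail for $n=3,4$. The group $B_3$ maps onto
the $(2,3,7)$ triangle group, with $\s_1$ going to an element of order $7$. Lift
the Fuchsian action to the line. The triangle group is perfect, so $B_3'$ has
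no fixed point. But $[\s_1^7,\s_2]$ acts trivially, whereas $B_k$ acts
faithfully on $A_k$. For $n=4$, compose with the homomorphism $B_4\to B_3$ which
identifies $\s_3$ with $\s_1$.

\sh{Orderable quotients}

In corollary \ref{inj} we cannot replace $B_{n-1}$ by $B_n$. The image of the
action in theorem \ref{orb} is orderable and not cyclic, and the kernel contains
$\Delta_{n-1}^{2m}\Delta_n^{-2}$.

\bigskip\noindent{\bf Final remark}\quad
We have not listed the cone actions of a given order, and theorem \ref{wild}
shows that any such list must be large. Our construction needs $m$ to be large,
and we do not know whether the orbifold action of order $2$ can be deformed.

\end{document}
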